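\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[teo]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\pr}{pr}
\newcommand{\eps}{\varepsilon}
\newcommand{\kk}{\Bbbk}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\oW}{\overline W}

\title[A sphere theorem for arbitrary reversibility]{A sphere theorem for Finsler manifolds\\ of arbitrary reversibility}
\author{Claude}
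\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C60, 53C20, 58E10}
\keywords{Finsler manifolds, flag curvature, sphere theorem, wave fronts}

\begin{document}

\begin{abstract}
A compact simply connected Finsler manifold whose flag curvature satisfies $16/25<K\leq 1$ is shown to be homeomorphic to a sphere. The constant depends neither on the dimension nor on the reversibility of the metric, whereas the one in Rademacher's sphere theorem tends to $1$ as the reversibility grows. Our proof replaces the length estimate for geodesic loops by a sheaf-theoretic study of an immersed wave front. Whether $16/25$ can be lowered to $1/4$ remains open.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}
The sphere theorem is one of the basic links between curvature and topology. In the form due to Berger \cite{be} and Klingenberg \cite{kl}, it states that a compact simply connected Riemannian $n$-manifold with sectional curvature $1/4<K\leq1$ is homeomorphic to $S^n$; by Brendle and Schoen \cite{bs}, it is even diffeomorphic to it. The homotopy type follows from Morse theory and two estimates. The lower curvature bound forces long geodesics to have index at least $n-1$, and Klingenberg's bound on the injectivity radius forces all geodesic loops to be long.

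The first estimate holds for the flag curvature of any Finsler metric $F$. The second one is sensitive to the {\em reversibility}
\[\lambda=\max\{F(-v)\mid F(v)=1\}\geq 1 .\]
Rademacher \cite{r1,r2} proved that a compact simply connected Finsler manifold with
\begin{equation}\label{rad}
\Big(\frac{\lambda}{1+\lambda}\Big)^2<K\leq 1
\end{equation}
has no non-trivial geodesic loop shorter than $\pi(1+1/\lambda)$, and deduced that it is a homotopy sphere. For $\lambda=1$ this is the classical condition, but the constant in \eqref{rad} tends to $1$ as $\lambda\to\infty$.

This left open whether the pinching has to depend on $\lambda$ and, more precisely, whether $1/4$ suffices for every Finsler metric. On the one hand, a compact simply connected manifold with $K\equiv1$ is a sphere for any value of $\lambda$ \cite{s1}. On the other hand, the length estimate cannot be improved: the Katok metrics \cite{z} have $K\equiv 1$ and closed geodesics of length $\pi(1+1/\lambda)$. As far as we know, no constant $\delta<1$ was available such that $\delta<K\leq1$ implies the sphere theorem for all Finsler metrics, even in a fixed dimension $n\geq4$.

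Here we show that the dependence on the reversibility can be removed.

\begin{teo}{\bf [Sphere theorem for arbitrary reversibility]}\label{main}
Let $(M,F)$ be a compact simply connected Finsler manifold without boundary, of dimension $n\geq2$, whose flag curvature satisfies
\[\frac{16}{25}<K\leq 1 .\]
Then $M$ is homeomorphic to $S^n$.
\end{teo}

By the Bonnet--Myers theorem \cite[\S 7.7]{bcs}, this yields:

\begin{cor}
The universal covering of a connected, forward complete Finsler manifold with $16/25<K\leq1$ is homeomorphic to a sphere.
\end{cor}

The hypothesis of Theorem~\ref{main} is weaker than \eqref{rad} as soon as $\lambda>4$, and it involves no bound on the Cartan tensor or on any other non-Riemannian quantity. We do not reach the constant $1/4$, so that form of the question stays open. In view of the complex projective spaces, the best constant valid for all Finsler metrics lies in $[1/4,16/25]$.

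Since short loops cannot be excluded, our proof makes no use of the injectivity radius. It is closer in spirit to Gromov's proof of the sphere theorem, worked out by Eschenburg \cite{e}, where an immersed geodesic sphere is filled by an immersed disc. However, local convexity is not at our disposal for the filling, because for a non-reversible metric the curvature of a wave front is controlled for only one of its two co-orientations. We use instead the action of the geodesic flow on sheaves, due to Guillermou, Kashiwara and Schapira \cite{gks}.

Section~\ref{s2} collects the facts needed from Morse theory and topology. The geodesics from a point $p$ with length between $5\pi/4$ and $2\pi$ have index $n-1$, and their endpoints sweep out an immersed annulus. In Section~\ref{s3} we show that this annulus determines the corresponding relative cohomology of the path spaces, as a sheaf in the endpoint. In Section~\ref{s4} the annulus is propagated forwards and backwards. In this way the (co)homology of the path spaces in degree $n-1$ acquires bases made of connected components, and comparing the two bases shows that the front at time $7\pi/4$ bounds an immersed manifold, unless $M$ is already a homology sphere. In Section~\ref{s5} we prove that such a filling also forces $M$ to be a homology sphere.

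\section{Preliminaries}\label{s2}
We refer to \cite{bcs,s2} for Finsler geometry. The metric $F$ is smooth and strongly convex away from the zero section, and $d$ denotes its (non-symmetric) distance. For $\rho>0$ we set $B_\rho=\{w\in TM\mid F(w)\leq\rho\}$. The base point projection $\pr$ and the exponential map $\exp$ both make $B_\rho$ a disc bundle over $M$; the time one map of the geodesic flow carries one structure to the other.

Until the proof of Theorem~\ref{main}, $(M,F)$ satisfies its assumptions and $n\geq4$. By compactness, after rescaling $F$ we can fix $\eps\in\,]0,\pi/8[$ such that
\[
\Big(\frac{\pi}{a}\Big)^2<K<\Big(\frac{2\pi}{b}\Big)^2,\qquad\text{where}\quad a=\frac{5\pi}4-\eps,\quad b=2\pi+\eps .
\]
Notice that $b-a<\pi$. Comparison of index forms (cf. \cite{r1,r2}) gives:
\begin{itemize}
\item geodesics of length $\leq\pi$ have no conjugate points;
\item geodesics of length $\leq b$ have index plus nullity at most $n-1$;
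\item geodesics of length $\geq a$ have index at least $n-1$, and those of length $\geq 5\pi/2$ have index at least $2n-2$.
\end{itemize}
Fix $p\in M$, let $S\subset T_pM$ be the unit sphere and let $\gamma_v$ be the geodesic with initial velocity $v\in S$. The map $e(v,t)=\gamma_v(t)$ is a local diffeomorphism on an open neighborhood $A^\circ$ of the annulus $A=S\times[a,b]$.

Let $P$ be the space of continuous paths $c\colon[-\infty,0]\to M$ with $c(-\infty)=p$, endowed with the uniform topology, and put $\varpi(c)=c(0)$. For $t\geq0$, let $P^t\subset P$ be the compact set of paths which are constant on $[-\infty,-t]$ and satisfy $d(c(r),c(r'))\leq r'-r$ for $r\leq r'$. We also put $P^\infty=P$. All these spaces are contractible. The fibers of $P$ and $P^t$ over $q$ are denoted by $\Omega_q$ and $\Omega_q^t$. As $M$ is simply connected, the (co)homology of $\Omega_q$ is canonically that of the loop space $\Omega=\Omega_p$, which is finite dimensional in each degree.

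\begin{remark}\label{straight}
Let $\rho<\pi$. By the Gauss lemma, a curve of length $\leq\rho$ starting at $x$ lifts through $\exp_x$, and the norm of the lift at any time is at most the length covered. Replacing longer and longer initial arcs by radial geodesics, we deform the curve into a geodesic. This deformation is continuous in the curve, keeps the endpoints and preserves the bound $1$ on the speed.
\end{remark}

Coefficients are taken in a finite prime field $\kk$, and cohomology is sheaf cohomology. We work in the bounded below derived category of sheaves of $\kk$-vector spaces, with the notation of \cite{ks}. Thus $\kk_Z$ is the constant sheaf on a locally closed set $Z$ extended by zero, $\cH^j$ are the cohomology sheaves, $\tau_{\leq j},\tau_{\geq j}$ are the truncations, and $D'=R\mathcal{H}om(\,\cdot\,,\kk_M)$. For bounded complexes, Verdier duality reads
\begin{equation}\label{verdier}
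\Hom(\cT,D'\cS)=H^n(M;\cT\otimes\cS)^* .
\end{equation}
A complex is called locally constant if its cohomology sheaves are. For $0\leq t<t'\leq\infty$ we set
\[
\cF_t=R\varpi_*\kk_{P^t},\qquad \cF_{t,t'}=R\varpi_*\kk_{P^{t'}\setminus P^t},\qquad \cP=\cF_\infty .
\]
There is a distinguished triangle $\cF_{t,t'}\to\cF_{t'}\to\cF_t$, whose stalk at $q$ gives the cohomology sequence of the pair $(\Omega_q^{t'},\Omega_q^t)$. The complex $\cP$ is locally constant, and $R\Gamma(M;\cF_t)=R\Gamma(M;\cP)=\kk$.

Straightening and reparametrizing, one identifies $\Omega_q^t$ up to homotopy with the usual sublevel of the energy on broken geodesics, so Morse theory applies (cf. \cite{mi,r2,s2}). In particular,
\begin{equation}\label{morse}
\begin{aligned}
H^i(\Omega_q^t)&=0 &&\text{if } t\leq b,\ i\geq n,\\
H^i(\Omega_q,\Omega_q^t)&=0 &&\text{if } t\geq a,\ i\leq n-2,\ \text{ or }\ t\geq 5\pi/2,\ i\leq 2n-3 .
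\end{aligned}
\end{equation}
Moreover, if $t\in\,]a,b[$ is not the length of a geodesic from $p$ to $q$, then $\cF_t$ is locally constant and of finite rank near $q$.

We end with some facts about $\Omega$. A theorem of McCleary \cite{mc} states that, if $X$ is a simply connected finite complex and the numbers $\dim H^j(\Omega X;\kk)$ are bounded, then the algebra $H^*(X;\kk)$ is generated by one element. If $H^*(M)$ is generated by one element of degree $m$ and $M$ is not a $\kk$-homology sphere, then $2\leq m\leq n/2$. The $E_2$ term of the Eilenberg--Moore spectral sequence is then the product of an exterior algebra and a divided power algebra, on classes of total degrees $m-1$ and $n+m-2$, whence
\begin{equation}\label{mono}
H^{n-1}(\Omega)=0,\qquad H^{n+m-2}(\Omega)\neq0 .
\end{equation}
We say that a class in $H^{n-1}(\Omega)$ (resp. $H_{n-1}(\Omega)$) is {\em annihilated} if its cup (resp. cap) product with every $y\in H^j(\Omega)$, $2\leq j\leq n-2$, is zero.

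\begin{lem}\label{hopf}
If there exist annihilated classes $\xi\in H^{n-1}(\Omega)$ and $u\in H_{n-1}(\Omega)$ with $\langle \xi,u\rangle\neq0$, then $M$ is a $\kk$-homology sphere.
\end{lem}
\begin{proof}
Assume that it is not. We first find $j\in[2,n-2]$ and classes $y\in H^j(\Omega)$, $x\in H_j(\Omega)$, at least one of them primitive, with $\langle y,x\rangle\neq0$.

If $H^3(M)\neq0$, it is enough to recall that the suspension $H^3(M)\to H^2(\Omega)$ is injective and has primitive image. Otherwise the torsion of $\pi_2(M)$ is prime to the characteristic. Let $r$ be the rank of $\pi_2(M)$ and let $N$ be the homotopy fiber of a map $M\to K(\mathbb Z^r,2)$ which is onto on $\pi_2$. Then $\Omega\simeq\Omega N\times (S^1)^r$ and $H_1(\Omega N)=0$. If $\Omega N$ has non-zero reduced homology in some degree $\leq n-2$, a class of lowest degree is primitive and serves as $x$. If not, the map $\kk[x_1,\dots,x_r]\to H^*(M)$, $\deg x_i=2$, is bijective in degrees $\leq n-1$ and injective in degree $n$. Hence $r\geq1$; then $n$ is even because $H^{n-1}(M)=0$, and $r=1$ because $\dim H^n(M)=1$. By \eqref{mono} this contradicts $\xi\neq0$.

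Now write the coproducts as $\Delta x=\sum x'\otimes x''$, $\Delta u=\sum u'\otimes u''$. For the Pontryagin product $xu$ we get
\[
0=\langle y\cup \xi,xu\rangle=\sum\pm\langle y,x'u'\rangle\langle \xi,x''u''\rangle .
\]
By primitivity, the terms in which both $x'$ and $u'$ have positive degree vanish. Those with $x'=1$ add up to $\pm\langle \xi,x(y\cap u)\rangle=0$. What remains is $\pm\langle y,x\rangle\langle \xi,u\rangle\neq0$, a contradiction.
\end{proof}

\section{Sheaves on the Annulus}\label{s3}
For $0<\rho<\pi$ consider the mutually transposed functors
\[
\Phi_\rho=R\exp_*\circ\pr^{-1},\qquad \Psi_\rho=R\pr_*\circ\exp^{-1},
\]
defined by means of $B_\rho$. The next lemma describes the quantization of the geodesic flow given by \cite{gks}; we include the argument in our setting.

\begin{lem}\label{flow}
The functors $\Phi_\rho$ and $\Psi_\rho$ are equivalences, $\Phi_\rho\cP\cong\cP$, and $\Psi_\rho D'\Phi_\rho\cong D'$ on bounded complexes. For finite $t<t'$ there are isomorphisms
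\[
\Phi_\rho\cF_t\cong\cF_{t+\rho},\qquad\Phi_\rho\cF_{t,t'}\cong\cF_{t+\rho,t'+\rho},
\]
compatible with the natural morphisms among these complexes.
\end{lem}
\begin{proof}
Appending a geodesic parameterized on $[-\rho,0]$ embeds $P^t\times_MB_\rho$ in $P^{t+\rho}$. By Remark~\ref{straight}, the image is a deformation retract over $M$. The last assertion follows by proper base change. The same remark shows that the kernel of $\Phi_\rho$ is a composition of kernels of functors $\Phi_{\rho'}$ with $\rho'$ arbitrarily small. So, to prove invertibility, we can assume that $\rho$ is small; the kernel is then $\kk_{\{d\leq\rho\}}$.

Its composition with the transpose of $\kk_{\{d<\rho\}}[n]$ has stalk
\[H_c^{*+n}\big(\{y\mid d(x,y)\leq\rho,\ d(x',y)<\rho\}\big)\]
at $(x,x')$. If $x\neq x'$, the forward spheres of radius $\rho$ about $x$ and $x'$ have no common outer conormal, since a conormal determines the geodesic. By the microsupport estimates \cite[Propositions 5.4.4 and 5.4.14]{ks}, the composition is locally constant off the diagonal. It vanishes for distant points, hence on the whole complement of the diagonal, and on the diagonal it is constant of rank one. The opposite composition is treated with backward spheres. Thus $\Phi_\rho$ and $\Psi_\rho$ are equivalences.

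The locally constant complexes $\pr^{-1}\cP$ and $\exp^{-1}\cP$ agree on the zero section, which is a deformation retract of $B_\rho$. Hence
\begin{equation}\label{transport}
\pr^{-1}\cP\cong\exp^{-1}\cP ,
\end{equation}
and $\Phi_\rho\cP\cong\cP$. Finally, \eqref{verdier} and the projection formula give
\begin{equation}\label{adj}
\Hom(\Psi_\rho\cT,D'\cS)=H^n(B_\rho;\exp^{-1}\cT\otimes\pr^{-1}\cS)^*=\Hom(\cT,D'\Phi_\rho\cS).
\end{equation}
As $\Psi_\rho$ is an equivalence, the morphism $\Psi_\rho D'\Phi_\rho\cS\to D'\cS$ corresponding to the identity is an isomorphism.
\end{proof}

Since $\cF_0=\kk_p$, for $r<r'<\pi$ the complexes $\cF_r$ and $\cF_{r,r'}$ are the direct images, under the finite-to-one map $\exp_p$, of the constant sheaves on $\{F\leq r\}$ and $\{r<F\leq r'\}$. They are concentrated in degree $0$, and so is $D'\cF_r$ if $r>0$.

\begin{lem}\label{ext}
Let $t,t',t''\in[a,b]$.
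\begin{itemize}
\item[(i)] If $t<t'\leq t''$ and $i\leq n-2$, then $\Ext^i(\cF_{t,t'},\cF_{t''})=0$, except for $i=0$ and $t'=t''$. In that case the natural morphism is a basis.
\item[(ii)] If $t<t'<t''$, the class of the triangle $\cF_{t',t''}\to\cF_{t,t''}\to\cF_{t,t'}$ is a basis of $\Ext^1(\cF_{t,t'},\cF_{t',t''})$.
\item[(iii)] If $t\leq t'<t''$, the natural morphism is a basis of $\Hom(\cF_{t',t''},\cF_{t,t''})$.
\end{itemize}
\end{lem}
\begin{proof}
By Lemma~\ref{flow}, $\Ext^*(\cF_t,\cF_{t'})=\Ext^*(\kk_p,\cF_{t'-t})$. For $t=t'$ this is $\kk$ in degree $0$. For $t<t'$, as $t'-t<\pi$, it is a finite sum of local cohomology groups of a closed $n$-ball, so it is concentrated in degree $n$. Claim (i) follows from the triangle $\cF_{t,t'}\to\cF_{t'}\to\cF_t$.

By (i), the connecting map $\Hom(\cF_{t,t'},\cF_{t'})\to\Ext^1(\cF_{t,t'},\cF_{t',t''})$ is bijective, which proves (ii). Lastly,
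\[\Ext^{-1}(\cF_{t',t''},\cF_t)=\Ext^{-1}(\cF_{t'-t,t''-t},\kk_p)=0,\]
because both complexes on the right are sheaves. Hence $\Hom(\cF_{t',t''},\cF_{t,t''})$ injects into $\Hom(\cF_{t',t''},\cF_{t''})$, and (iii) follows from (i).
\end{proof}

For $a\leq t<t'\leq b$ define the sheaf $\cM_{t,t'}=e_!\kk_{S\times]t,t']}$. Its dual is $D'\cM_{t,t'}=e_!\kk_{S\times[t,t'[}$. The following Thom isomorphism is the starting point of our construction. It holds on the whole annulus, even in the presence of short geodesic loops.

\begin{prop}\label{thom}
There are isomorphisms $\cF_{t,t'}[n-1]\cong\cM_{t,t'}$, $a\leq t<t'\leq b$, compatible with the natural inclusions and quotients.
\end{prop}
\begin{proof}
For $(v,t)\in A$, the index form of $\gamma_v|_{[0,t]}$ is negative definite on the fields $r\mapsto\sin(\pi r/t)E(r)$, with $E$ parallel and orthogonal to $\gamma_v$. These maximal negative subspaces form an orientable bundle of rank $n-1$ over $A$. Exponentiate a small disc bundle with an auxiliary Riemannian metric, and parameterize the resulting curves by arc length. We get a map to $P$ over $M$, such that the disc at $(v,t)$ lies in $P^t$ and its boundary in $P^{t-\eta}$, for a uniform $\eta>0$. For $t'-t\leq\eta$ it induces a morphism $\cF_{t,t'}\to\cM_{t,t'}[1-n]$, which is an isomorphism on each stalk by Morse theory.

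Assume that $\cF_{t',b}[n-1]\cong\cM_{t',b}$ and $0<t'-t\leq\eta$. Then $\cF_{t,b}[n-1]$ and $\cM_{t,b}$ are extensions of $\cM_{t,t'}$ by $\cM_{t',b}$. The second one does not split. Indeed, the diagonal is open and closed in $A^\circ\times_MA^\circ$, so $\kk_Z$ is a direct summand of $e^{-1}e_!\kk_Z$, naturally in $Z\subset A$. A splitting would therefore give one of $\kk_{S\times]t,b]}\to\kk_{S\times]t,t']}$, which does not exist. By Lemma~\ref{ext}(ii), the two sheaves are isomorphic. Thus $\cF_{t,b}[n-1]\cong\cM_{t,b}$ for all $t$, by induction.

Fix such an isomorphism for $t=a$. By Lemma~\ref{ext}(iii), it identifies each $\cF_{t,b}[n-1]$ with the subsheaf $\cM_{t,b}$. Passing to subquotients we conclude.
\end{proof}

We also need compatibility with cup products. Put $\cL=\tau_{\leq n-2}\cP$ and call $\kk_M\to\cL$ the unit. By an {\em action} on a bounded complex $\cS$ we mean a left inverse $\cS\otimes\cL\to\cS$ of the morphism induced by the unit. A morphism is {\em equivariant} if it commutes with given actions. An action lets each $y\in H^j(\Omega)$, $j\leq n-2$, operate on the stalks.

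Let $f\colon Y\to M$ be a map from a compact space, and let $f^{-1}\cL\to\kk_Y$ be a left inverse of the unit. Then $Rf_*\kk_Z$ has an action for any locally closed $Z\subset Y$. On the stalk at $q$, the class $y$ operates as the cup product with a class $\bar y\in H^j(f^{-1}(q))$. Any lift of $f$ to $P$ provides such a left inverse. In this way we get actions on $\cF_t$, where $\bar y$ is the restriction of $y$, and on $\cM_{t,t'}$, using the geodesics as a lift of $e$. Actions are carried along by $D'$, by transposition, and by $\Phi_\rho$ and $\Psi_\rho$, by \eqref{transport} and the projection formula.

\begin{lem}\label{equi}
The isomorphisms $\Phi_\rho\cF_t\cong\cF_{t+\rho}$ and $\Psi_\rho D'\Phi_\rho\cS\cong D'\cS$, and the morphisms $\cM_{t,t'}[1-n]\cong\cF_{t,t'}\to\cF_{t'}$, are equivariant.
\end{lem}
\begin{proof}
The failure of equivariance of a morphism $\cS\to\cT$ factors through $\cS\otimes\tau_{\geq1}\cL$, an iterated extension of copies of $\cS[-j]$, $1\leq j\leq n-2$. So it vanishes when $\Ext^j(\cS,\cT)=0$ for those $j$. By Lemma~\ref{ext} and its proof, this settles the first and the third case.

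For the second one, a morphism $\cT\to D'\cS$ is equivariant if and only if the corresponding functional in \eqref{verdier} equalizes the two maps $H^n(M;\cT\otimes\cL\otimes\cS)\to H^n(M;\cT\otimes\cS)$. For the two outer terms of \eqref{adj} this is the same condition on $B_\rho$. So \eqref{adj} preserves equivariance, and the identity is equivariant.
\end{proof}

\section{Fillings of the Wave Front}\label{s4}
Set $T=7\pi/4$ and $\Lambda=S\times\{T\}\subset A$. We propagate the annulus forwards by $\pi/2$ and backwards by $\pi/4$. Writing $z=(v,t)$, consider the compact spaces $E^\pm$, with maps $f\colon E^\pm\to M$ and $g\colon E^\pm\to[-\eps,+\infty[$, given by
\begin{align*}
E^+&=\{(z,w)\in A\times B_{\pi/2}\mid \pr w=e(z)\},& f&=\exp w,& g&=t+\tfrac\pi2-T,\\
E^-&=\{(z,w)\in A\times B_{\pi/4}\mid \exp w=e(z)\},& f&=\pr w,& g&=T+\tfrac\pi4-t .
\end{align*}
Both are disc bundles over $A$. The sign will be omitted in statements which hold for either choice, and $E_q$ denotes $f^{-1}(q)$.

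For $|s|<\eps$ put $\cK_s=Rf_*\kk_{\{g>s\}}$. By Lemma~\ref{flow} and Proposition~\ref{thom},
\begin{equation}\label{K}
\begin{aligned}
\cK^+_s&=\Phi_{\pi/2}\cM_{T+s-\pi/2,\,b}\cong\cF_{T+s,\,5\pi/2+\eps}[n-1],\\
\cK^-_s&=\Psi_{\pi/4}D'\cM_{a,\,T-s+\pi/4}\cong D'\big(\cF_{\pi-\eps,\,T-s}[n-1]\big),
\end{aligned}
\end{equation}
naturally in $s$. We compare these complexes with
\[
\cX_s^+=\cF_{T+s,\infty}[n-1],\qquad \cX^-_s=D'\big(\cF_{T-s}[n-1]\big).
\]
From \eqref{morse}, and since $D'\cF_{\pi-\eps}$ lies in degree $0$,
\begin{equation}\label{XK}
\cH^j(\cX_s)\to\cH^j(\cK_s)\ \text{ is bijective for $j\leq n-3$ and injective for $j=n-2$.}
\end{equation}
We say that $s$ is {\em regular} at $q$ if no geodesic from $p$ to $q$ has length $T+s$ or $T-s$. This excludes finitely many values. In that case $\cX_s$ is locally constant near $q$, and
\[
\cH^j(\cX_s^+)_q=H^{n-1+j}(\Omega_q,\Omega_q^{T+s}),\qquad \cH^j(\cX_s^-)_q=H_{n-1-j}(\Omega_q^{T-s}).
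\]
We say that $s>0$ is {\em small} at $q$ if all the values in $]0,s]$ are regular.

An element $\xi$ of $\cH^0(\cK_s)_q$ is a locally constant function on $E_q$ which vanishes on $\{g\leq s\}$. By \eqref{XK} it determines a class $[\xi]$, which lies in $H^{n-1}(\Omega)$ for the sign $+$ and in $H_{n-1}(\Omega)$ for the sign $-$. The map $\xi\mapsto[\xi]$ is a morphism from $\cH^0(\cK_s)$ to a constant sheaf.

For $z=(v,t)$ with $|t-T|\leq\eps$, the geodesic $\gamma_v$ defines points
\[
\kappa^+(z)=\big((v,t-\tfrac\pi2),\tfrac\pi2\dot\gamma_v(t-\tfrac\pi2)\big)\in E^+,\qquad
\kappa^-(z)=\big((v,t+\tfrac\pi4),\tfrac\pi4\dot\gamma_v(t)\big)\in E^- .
\]
The maps $\kappa^\pm$ are embeddings, with $f\circ\kappa^\pm=e$ and $g\circ\kappa^\pm=\pm(t-T)$.

\begin{remark}\label{minima}
Any local minimum point of $g|_{E_q}$ at which $|g|<\eps$ lies in the image of $\kappa$. Indeed, $e$ identifies $E_q^+$ locally with the set $\{a\leq t\leq b,\ r\leq\pi/2\}$, where $r$ is the length of the nearby geodesic ending at $q$. At a local minimum of $t$ with $t>a$, we have $r=\pi/2$ and $\mathrm dt$ is a positive multiple of $-\mathrm dr$. These covectors are the Legendre transforms of the unit velocities of the two geodesics, which therefore join smoothly. For $E_q^-$ one maximizes $t$ on $\{r\leq\pi/4\}$, where now $r$ is the length of the geodesic starting at $q$, and gets $\mathrm dt=\mathrm dr$.
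\end{remark}

For a connected component $C$ of a fiber $E_q$, set $\omega(C)=q$ and $\mu(C)=\min_Cg$. Let $W\subset\oW\subset W_*$ be the sets of all the components with $\mu>0$, $\mu\geq0$ and $\mu>-\eps$, respectively.

\begin{lem}\label{etale}
For $|s|<\eps$, the components of $E_q$ with $\mu>s$ are finite in number, and their characteristic functions $1_C$ are a basis of $\cH^0(\cK_s)_q$. Moreover, $W_*$ has a Hausdorff topology such that:
\begin{itemize}
\item[(i)] $\omega\colon W_*\to M$ is a local homeomorphism, and the natural map from $\bigcup_{C\in W_*}C$ to $W_*$ is continuous and proper;
\item[(ii)] the class $[C]=[1_C]$ is locally constant on $W_*$;
\item[(iii)] $W$ is open, $\oW$ is compact, and each connected component of $\oW$ meets $\{\mu=0\}$.
\end{itemize}
\end{lem}
\begin{proof}
By \eqref{XK}, $\cH^0(\cK_s)_q$ is finite dimensional for regular $s$, hence for all $s$. So only finitely many open and closed subsets of $E_q$ lie in $\{g>s\}$. In a compact Hausdorff space each component is the intersection of its open and closed neighborhoods, and the first assertion follows.

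Given $C\in W_*$ over $q$, choose a regular $s<\mu(C)$. For a sufficiently small ball $U$ about $q$, there is an open and closed subset $N_C$ of $f^{-1}(U)$, contained in $\{g>s\}$, with $N_C\cap E_q=C$. Then $Rf_*\kk_{N_C}$ is a direct summand of $\cK_s|_U$, so its cohomology sheaves of degree $\leq n-3$ are constant. In particular, the sets $N_C\cap E_{q'}$, $q'\in U$, are non-empty and connected. Taking the maps $q'\mapsto N_C\cap E_{q'}$ as charts, we get a Hausdorff topology with properties (i) and (ii).

The function $\mu$ is lower semicontinuous, so $W$ is open. It is continuous where $\mu<\eps$, by Remark~\ref{minima} and because $e$ is open. If $s$ is small at $q$, the number of components with $\mu>-s$ is constant near $q$. Hence, over a neighborhood of $q$, the set $\oW$ is a closed subset of finitely many charts, and so it is compact. Finally, near a minimum point of $g|_C$ there are points of $E$ where $g$ is smaller, and they lie in $N_C$. Thus $\mu$ has no local minimum on $W_*$, which completes (iii).
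\end{proof}

Linear relations among the classes $[C]$ have the following consequence.

\begin{lem}\label{relation}
Let $s$ be small at $q$ and let $\xi\in\cH^0(\cK_{-s})_q$ satisfy $[\xi]=0$. Then $[C]$ is annihilated for every component $C$ on which $\xi\neq0$.
\end{lem}
\begin{proof}
Let $y\in H^j(\Omega)$, $2\leq j\leq n-2$. It operates on $H^*(E_q,\{g\leq-s\})$ as the cup product with a class $\bar y\in H^j(E_q)$. Since $C$ is open and closed, $\bar y\cup\xi=0$ implies $\bar y\cup1_C=0$.

For the sign $+$, the morphism $\cK_{-s}^+\to\cF_{5\pi/2+\eps}[n-1]$ is equivariant by Lemma~\ref{equi}. It kills $\xi$, hence $\bar y\cup\xi$. It is injective on $\cH^j$, because $H^{n-2+j}(\Omega_q^{T-s})=0$. So $\bar y\cup\xi=0$, and therefore $y\cup[C]$ vanishes on $\Omega_q^{5\pi/2+\eps}$. Its degree is at most $2n-3$, so it is zero by \eqref{morse}.

For the sign $-$, the morphism $\cX_{-s}^-\to\cK^-_{-s}$ is equivariant by Lemma~\ref{equi}. Regard $\xi$ and $1_C$ as elements of $H_{n-1}(\Omega_q^{T+s})$. The class $y\cap\xi$ vanishes in $\Omega_q$ and has degree at most $n-3$, so it vanishes in $\Omega_q^{T+s}$ by \eqref{morse}. Hence $\bar y\cup\xi=0$ and $\bar y\cup1_C=0$. By \eqref{XK} we get $y\cap1_C=0$, and so $y\cap[C]=0$.
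\end{proof}

Next we relate the two signs. Let $s$ be small at $q$ and put $\Pi=\Lambda\cap e^{-1}(q)$, a finite set. By Remark~\ref{minima}, the components of $E_q$ with $\mu>-s$ are those in $\oW$. For $\xi\in\cH^0(\cK^\pm_{-s})_q$ let $\hat\xi=\xi\circ\kappa^\pm\in\kk^\Pi$, and let $Z^\pm\subset\kk^\Pi$ be the space of these functions. We endow $\kk^\Pi$ with its standard bilinear form.

\begin{lem}\label{pairing}
There is a constant $c\neq0$ such that, for all $\xi^\pm\in\cH^0(\cK^\pm_{-s})_q$,
\[
\big\langle[\xi^+],[\xi^-]\big\rangle=c\sum_{z\in\Pi}\hat\xi^+(z)\,\hat\xi^-(z).
\]
Any function orthogonal to $Z^\mp$ has the form $\hat\xi$, with $\xi\in\cH^0(\cK^\pm_{-s})_q$ and $[\xi]=0$.
\end{lem}
\begin{proof}
Write $\cM=\cM_{T-s,T+s}\cong\cF_{T-s,T+s}[n-1]$. As in \eqref{K}, the complex $Rf_*\kk_{\{-s<g\leq s\}}$ is isomorphic to $\cM$ for the sign $+$ and to $D'\cM$ for the sign $-$. Restriction along $\kappa^\pm$ maps it to $\cM$ and to $D'\cM$, respectively. By Lemma~\ref{ext}(iii), these two endomorphisms are scalars.

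They are injective on the stalks at $q$. Indeed, take a non-zero locally constant function on $E_q\cap\{g\leq s\}$ which vanishes on $\{g\leq-s\}$. The minimum of $g$ on its support is a local minimum of $g|_{E_q}$, so it is attained on $\kappa(\Pi)$. Thus restriction along $\kappa^+$ and $\kappa^-$ identifies
\[H^{n-1}(\Omega_q^{T+s},\Omega_q^{T-s})\quad\text{and}\quad H_{n-1}(\Omega_q^{T+s},\Omega_q^{T-s})\]
with $\kk^\Pi$, and the Kronecker pairing becomes a non-zero multiple of the standard form. The functions $\hat\xi^\pm$ are the images in these groups of $\xi^+\in H^{n-1}(\Omega_q,\Omega_q^{T-s})$ and $\xi^-\in H_{n-1}(\Omega_q^{T+s})$. This gives the formula.

A cohomology class orthogonal to $Z^-$ vanishes in $H^{n-1}(\Omega_q^{T+s})$, so it is the coboundary of an element of $H^{n-2}(\Omega_q^{T-s})$. Take as $\xi$ the coboundary of this element in $H^{n-1}(\Omega_q,\Omega_q^{T-s})$. Likewise, a homology class orthogonal to $Z^+$ vanishes in $H_{n-1}(\Omega_q,\Omega_q^{T-s})$, so it comes from an element of $H_n(\Omega_q,\Omega_q^{T+s})$. Take as $\xi$ its boundary in $H_{n-1}(\Omega_q^{T+s})$.
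\end{proof}

For $z\in\Lambda$, let $C^\pm(z)$ be the component of $E^\pm_{e(z)}$ through $\kappa^\pm(z)$, and put
\[\Lambda^\pm=\{z\in\Lambda\mid C^\pm(z)\in\oW^\pm\}.\]
By Lemma~\ref{etale} and Remark~\ref{minima}, $\Lambda^\pm$ is closed and $C^\pm$ maps it continuously onto $\{\mu=0\}$. A point $z\in\Lambda^\pm$ is {\em simple} if no other point of $\Lambda$ determines the same component, and {\em multiple} otherwise. These notions do not depend on $\kk$.

\begin{remark}\label{simple}
The simple points of $\Lambda^\pm$ form an open subset of $\Lambda$. Indeed, if $z$ is simple, $\kappa(z)$ is the only minimum point of $g$ on $C(z)$. On a nearby component $C'$, any minimum point is then close to $\kappa(z)$. By Remark~\ref{minima} it equals $\kappa(v',t')$, where $(v',t')$ is the unique preimage of $\omega(C')$ near $z$. This also shows that $\mu(C')=\pm(t'-T)$.
\end{remark}

We call $\oW^\pm$ a {\em filling} if $\Lambda^\pm=\Lambda$ and all its points are simple. By Lemma~\ref{etale} and Remark~\ref{simple}, a filling is a compact connected $n$-manifold with boundary $\Lambda$, and $\omega$ is an immersion extending $e|_\Lambda$ to the side $\pm(t-T)\geq0$.

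\begin{prop}\label{fill}
If $M$ is not a $\kk$-homology sphere, then $\oW^+$ or $\oW^-$ is a filling.
\end{prop}
\begin{proof}
We begin with the following claim: {\em if $z$ is a multiple point of $\Lambda^\mp$, then it is a simple point of $\Lambda^\pm$, the class $[C^\pm(z)]$ is annihilated, and $\langle[C^+(z)],[C^-(z)]\rangle\neq0$.}

Let $z'\neq z$ satisfy $C^\mp(z')=C^\mp(z)$. The function $1_z-1_{z'}$ is orthogonal to $Z^\mp$. By Lemma~\ref{pairing} it equals $\hat\xi$, where $\xi\in\cH^0(\cK_{-s}^\pm)_{e(z)}$ and $[\xi]=0$. Apply this first with coefficients in $\mathbb F_3$. Then $\hat\xi$ takes the value $1$ only at $z$, so $z$ is a simple point of $\Lambda^\pm$. Going back to $\kk$, the rest of the claim follows from Lemmas~\ref{relation} and~\ref{pairing}.

Assume now that $\Lambda^+$ has no multiple points. Then it is open and closed in $\Lambda$. If $\Lambda^+=\Lambda$, then $\oW^+$ is a filling. If $\Lambda^+=\emptyset$, then $Z^+=0$ over every point, so $Z^-=\kk^\Pi$ by Lemma~\ref{pairing}, and $\oW^-$ is a filling.

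If $\Lambda^+$ has a multiple point, the claim shows that
\[\Lambda_0=\{z\in\Lambda^-\mid [C^-(z)]\text{ is annihilated}\}\]
is non-empty. By Lemma~\ref{etale}(ii), it is open and closed in $\Lambda^-$. It contains no multiple point of $\Lambda^-$, since at such a point the claim would provide two classes as in Lemma~\ref{hopf}. Hence $\Lambda_0$ is open and closed in $\Lambda$, and $\oW^-$ is a filling.
\end{proof}

\section{Topology of the Manifold}\label{s5}
Throughout this section $\oW$ is a filling, of either sign, with interior $W$. By Lemma~\ref{etale}, the sheaf $\cA=\cH^0(\cX_0)$ is $(\omega|_W)_!\kk_W$, and we have a triangle
\begin{equation}\label{tri}
\cA\to\cX_0\to\tau_{\geq1}\cX_0 .
\end{equation}
Since $R\Gamma(M;\cX_0^+)=0$ and $R\Gamma(M;\cX_0^-)=\kk[1-2n]$, it follows that
\begin{equation}\label{Hc}
H_c^i(W)=H^i(M;\cA)\cong H^{i-1}(M;\tau_{\geq1}\cX_0),\qquad i\leq n .
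\end{equation}
In particular $H^1_c(W)=0$. As $W$ is connected, orientable and non-compact, Poincar\'e duality gives $H^{n-1}(W)=H^n(W)=0$ and $H^n_c(W)=\kk$.

\begin{lem}\label{const}
The sheaves $\cH^j(\cX_0)$, $j\geq1$, are constant. If $s$ is small at $q$, they coincide with $\cH^j(\cX_{-s})$ near $q$.
\end{lem}
\begin{proof}
The cone $\cS$ of $\cX_0\to\cX_{-s}$ is $\cM_{T-s,T}$ or $D'\cM_{T,T+s}$. Near $q$ it is a sum, indexed by $\Pi$, of constant sheaves on closed half-spaces through $q$. As $\oW$ is a filling, $E_q$ has exactly $\#\Pi$ components with $\mu=0$. Counting dimensions, $\cH^0(\cX_{-s})\to\cS$ is onto at $q$, hence near $q$. This proves the second assertion. The first one follows, because $\cX_{-s}$ is locally constant near $q$ and $M$ is simply connected.
\end{proof}

For the sign $+$ it is convenient to have a bounded version of \eqref{tri}. Define $\cY$ by the first of the triangles
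\begin{equation}\label{Y}
\cY\to\tau_{\leq n-1}\cP\to\cF_T,\qquad\qquad \cA[1-n]\to\cY\to\cQ[-n].
\end{equation}
The second one then follows from \eqref{morse}, with
\[\cQ=\operatorname{coker}(\cH^{n-1}\cP\to\cH^{n-1}\cF_T)=\ker(\cH^1\cX_0^+\to\cH^n\cP).\]
This sheaf is constant by Lemma~\ref{const}.

We say that the filling is {\em split} if the unit $\kk_W\to\omega^{-1}\cP$ has a left inverse on $W$. Concatenation $\Omega\times P\to P$ induces a morphism $\cP\to H^*(\Omega)\otimes\cP$. Composing it with such a left inverse, we get a morphism which is bijective on stalks, so that
\begin{equation}\label{product}
\omega^{-1}\cP\cong\bigoplus_jH^j(\Omega)\otimes\kk_W[-j]\quad\text{on } W.
\end{equation}

\begin{lem}\label{split}
If a filling exists, then a split filling exists.
\end{lem}
\begin{proof}
{\em First case: $\omega$ is not injective on $\oW$.} Let $1\leq j\leq n-3$. By \eqref{XK} and Lemma~\ref{const}, for each $C\in\oW$ the group $H^j(C)$ is a subspace of the stalk of the constant sheaf $\cH^j(\cX_0)$. This subspace is locally constant in $C$, since it is the stalk of the direct summand $R^jf_*\kk_{N_C}$. As $\oW$ is connected, it does not depend on $C$. But two different components of the same fiber give independent subspaces. Hence $H^j(C)=0$ for all $C\in\oW$.

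Let $h\colon\bigcup_{C\in W}C\to W$ be the natural proper map. We have shown that $\tau_{\leq n-3}Rh_*\kk=\kk_W$. The map $f=\omega\circ h$ is null-homotopic, because $e$ is, so it lifts to $P$. This gives a morphism $\omega^{-1}\cP\to Rh_*\kk$ and, by truncation, a left inverse of $\kk_W\to\omega^{-1}\tau_{\leq n-3}\cP$. The obstructions to extending it to $\omega^{-1}\cP$ lie in the groups $H^{j+1}(W;H_j(\Omega))$, $j\geq n-2$, which vanish. So the filling is split.

\smallskip\noindent
{\em Second case: $\omega$ is injective on $\oW$.} Then $e|_\Lambda$ is an embedding, there are no multiple points for either sign, and $\cA$ vanishes on $e(\Lambda)$. Hence the space $\oW$ of the opposite sign is either a filling or, by Lemma~\ref{etale}(iii), empty. Let us rule out the latter.

If $\oW^-=\emptyset$, then $\cH^{n-1}\cF_T=0$. So $\cQ=0$ and $\cA\to\cH^{n-1}\cP$ is onto, which forces $H^{n-1}(\Omega)=0$. From \eqref{Y} we get the contradiction
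\[H^n_c(W)\cong H^{2n-1}(M;\tau_{\leq n-1}\cP)\cong H^{n-1}(\Omega)=0.\]
If $\oW^+=\emptyset$, then $H^{n-1}(\Omega_q,\Omega_q^{T-s})=0$ for all $q$ and all $s$ small at $q$. As $\cX_0^-$ and $\cX_s^-$ have the same stalk at $q$, the map $\cA_q\to H_{n-1}(\Omega)$ is onto and $\tau_{\geq1}\cX_0^-\cong D'(\cL[n-1])$. Again $H^{n-1}(\Omega)=0$, and \eqref{Hc}, \eqref{verdier} give the contradiction
\[H^n_c(W)^*\cong H^n(M;\cL)\cong H^{n-1}(M;\tau_{\geq n-1}\cP)=H^{n-1}(\Omega)=0.\]

Thus $\oW^+$ and $\oW^-$ are both fillings and, by the first case, we can assume that both are embedded. They lie on opposite sides of $\Lambda$, so $M\setminus\Lambda$ is the disjoint union of $W^+$ and $W^-$. The maps
\[
H^{n-1}(\Lambda)\to H^{n-1}(\Lambda;\cP)\to H_c^n(W^+;\cP)\oplus H^n_c(W^-;\cP)
\]
are injective, because $\Lambda$ lifts to $P$ and $H^{n-1}(M;\cP)=0$. So, for one of the signs, $H^n_c(W)\to H^n_c(W;\cP)$ is non-zero. Let $\beta\in H^j(W)$, $0<j<n-1$, for that sign. Since $\Lambda$ is a sphere, $\beta$ extends to $M$, and hence it vanishes in $H^j(W;\cP)$. If $\beta\neq0$, the generator of $H^n_c(W)$ is a multiple of $\beta$ by Poincar\'e duality, so it vanishes in $H^n_c(W;\cP)$, which is absurd. Therefore $W$ is acyclic, all the obstruction groups are zero, and this filling is split.
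\end{proof}

\begin{prop}\label{sphere}
If a split filling exists, then $M$ is a $\kk$-homology sphere.
\end{prop}
\begin{proof}
Assume that the sign is $-$, and tensor \eqref{tri} with $\cP$. The complex $\tau_{\geq1}\cX_0^-$ has constant cohomology sheaves in degrees $\leq n-1$, so $R\Gamma(M;\tau_{\geq1}\cX_0^-\otimes\cP)$ lies in degrees $\leq n-1$. Similarly, $R\Gamma(M;\cX_0^-\otimes\cP)$ lies in degrees $\geq2n-1$. Hence $H^{n+j}(M;\cA\otimes\cP)=0$ for $1\leq j\leq n-2$. By \eqref{product}, this group contains $H^n_c(W)\otimes H^j(\Omega)$. So $H^j(\Omega)=0$ for $1\leq j\leq n-2$, and $M$ is a $\kk$-homology sphere.

Assume that the sign is $+$. As $R\Gamma(M;\cP)=\kk$, the groups $\Ext^i(\tau_{\leq n-1}\cP,\cP)$ and $\Ext^i(\cQ[-n],\cP)$ vanish for $i\geq1$. Thus, for $j\geq n$, \eqref{Y} and Lemma~\ref{flow} give
\[
H^j(W;\omega^{-1}\cP)=\Ext^j(\cA,\cP)\cong\Ext^{j-n+2}(\cF_T,\cP)\cong\Ext^{j-n+2}(\kk_p,\cP).
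\]
The last group is $H^{j-2n+2}(\Omega)$, while the first one contains $H^j(\Omega)$ by \eqref{product}. Therefore
\[
\dim H^j(\Omega)\leq\dim H^{j-2n+2}(\Omega)\qquad\text{for all } j\geq n .
\]
So the Betti numbers of $\Omega$ are bounded, and $H^*(M)$ is generated by one element by McCleary's theorem. Moreover $H^j(\Omega)=0$ for $n\leq j\leq 2n-3$. This is incompatible with \eqref{mono}, unless $M$ is a $\kk$-homology sphere.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{main}]
For $n\leq3$, every compact simply connected manifold without boundary is a homotopy sphere. Let $n\geq4$. By Proposition~\ref{fill}, Lemma~\ref{split} and Proposition~\ref{sphere}, $M$ is a homology sphere over every finite prime field, hence over $\mathbb Z$. Being simply connected, it is a homotopy sphere. The conclusion follows from the classification of surfaces and the solution of the topological Poincar\'e conjecture \cite{sm,f,mt}.
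\end{proof}

\begin{remark}
The constant $16/25$ arises as follows. If $\delta<K<1$ and $\ell=\pi/\sqrt\delta$, the annulus covers the lengths in $[\ell,2\pi]$. To obtain \eqref{XK}, it has to be moved forwards until its outer boundary reaches $2\ell$, and backwards until its inner boundary reaches $\pi$. The two resulting intervals, $[3\ell-2\pi,2\ell]$ and $[\pi,3\pi-\ell]$, contain a common level $T$ exactly when $\ell\leq5\pi/4$.
\end{remark}

\end{document}
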